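\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\gep}{\varepsilon}
\newcommand{\lla}{\langle\!\langle}
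\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Quantum lattice gases with dephasing]{Hydrodynamic limit and Fick's law for interacting quantum lattice gases with dephasing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fermions or spins $1/2$ on $\Z^d$ with a finite range, particle conserving and possibly disordered Hamiltonian, in a potential that is white noise in time. The noise randomizes phases and moves no particle. Assuming that the nearest neighbor hopping amplitudes are bounded away from zero, we prove that, for almost every realization of the disorder, the density obeys a nonlinear diffusion equation on large scales. This holds in every dimension and for every strength of the interaction and of the disorder, however weak the noise. The diffusion matrix is given by the Green--Kubo formula and is uniformly elliptic. For a chain between two reservoirs we also prove Fick's law for the stationary current. The results cover the XXZ model with dephasing, with or without random fields.
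\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lattice gases with dephasing}
Conserved densities of generic quantum many-body systems are believed to spread diffusively. For an isolated interacting system a proof seems far away, and much of the literature deals with systems exposed to a fluctuating potential (see the review \cite{LPS}).

Given a finite set $\Lambda$, take the Hilbert space with orthonormal basis $|\eta\rangle$, $\eta\in\{0,1\}^\Lambda$. Let $c_x$ be the annihilation operators, either of fermions or of hard-core bosons (that is, spins $1/2$), and let $n_x:=c_x^*c_x$. Given a Hamiltonian $H$, independent Brownian motions $\beta_x$ and $\gamma>0$, the wave function solves
\begin{equation}\label{eq:sse}
\dd\psi=-\ii H\psi\,\dd t-\ii\sqrt{2\gamma}\,\sum_x n_x\psi\circ\dd\beta_x .
\end{equation}
For a density matrix $\rho$ we write $\rho(X):=\tr(\rho X)$. The density matrix averaged over the noise evolves by $\rho_t(X)=\rho_0(e^{tL}X)$, where
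\begin{equation}\label{eq:L}
L:=A-\gamma Q,\qquad AX:=\ii[H,X],\qquad QX:=\sum_x[n_x,[n_x,X]].
\end{equation}
This noise is called \emph{dephasing}. It leaves every $n_x$ unchanged, so all the transport is due to $H$.

\begin{rem}\label{rem:free}
For a single particle, or for free fermions, $L$ preserves the span of the operators $c_x^*c_y$, and much is known. Diffusion of one particle goes back to \cite{OE}, and it has been proved for Markovian noise with static disorder in \cite{Sch}. For the free chain, the stationary current between two reservoirs \cite{Zn1} and the spectrum of $L$ \cite{MEP} can be computed.
\end{rem}

\subsection{Interacting and disordered models}
The basic interacting example is the XXZ model in a static field $\omega$,
\begin{equation}\label{eq:xxz}
H=\sum_{\{x,y\}:\,|x-y|=1}\big(c_x^*c_y+c_y^*c_x+2\Delta\,n_xn_y\big)+\sum_x\omega_xn_x .
\end{equation}
Now the equations for the correlation functions do not close. Simulations in one dimension indicate that any $\gamma>0$ makes the transport diffusive, both without field \cite{Zn2} and with a random field \cite{ZMCG}. Perturbation theory for $\gamma\to\infty$ leads to a classical exclusion process \cite{BBJ,CB}. On the rigorous side there are lower bounds on Green--Kubo coefficients of open spin chains \cite{AD} and, without noise, a derivation of the Euler equations that is conditional on an ergodic hypothesis \cite{NY}. To our knowledge, neither the diffusion equation nor Fick's law has been proved for \eqref{eq:xxz} with $\Delta\ne0$ at any fixed $\gamma$. We prove both here, for a general class of Hamiltonians.

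\begin{rem}\label{rem:cgg}
Our setting is suggested by the work of Caravenna, Giacomin and Gubinelli \cite{CGG} on semiflexible heteropolymers. They study products $\omega_1r_1\omega_2r_2\cdots$ of frozen rotations $\omega_k$ and thermal rotations $r_k$. Quadratic quantities become linear on the tensor square. There the thermal average is a contraction that the frozen rotations, being isometries, cannot undo. A telescopic corrector then isolates the diffusive part of the motion.

The propagator of \eqref{eq:sse} is a limit of such products, with $e^{-\ii H\dd t}$ frozen and the phases thermal, and \eqref{eq:L} generates its averaged tensor square. Our argument resembles theirs in outline, with two differences. The contraction is measured by the entropy, which is unitarily invariant like the operator norm, but is extensive. Moreover the noise is assumed irreducible in \cite{CGG}, while ours fixes every function of $\eta$. The corrector must therefore be built from $H$, and this is the main part of the work.
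\end{rem}

\subsection{The diffusive scaling}
Call an operator \emph{neutral} if it commutes with the number of particles. The disorder $\omega$ belongs to a compact metric space $\Omega$ on which $\Z^d$ acts by homeomorphisms $\theta_x$; the case without disorder is that of a single point. Let $\cA$ be the space of neutral polynomials in finitely many $c_x,c_x^*$, $x\in\Z^d$, with coefficients in $C(\Omega)$. For $f\in\cA$, let $\tau_xf(\omega)$ be the translate by $x$ of $f(\theta_x\omega)$.

\begin{assumption}\label{ass:dis}
The law $\bbP$ of $\omega$ is invariant and ergodic under $(\theta_x)_{x\in\Z^d}$.
\end{assumption}

For a finite set $I$ of sites, $\eta^I$ is the configuration $\eta$ with the sites of $I$ flipped. A \emph{bond} is a pair of nearest neighbors.

\begin{assumption}\label{ass:H}
The Hamiltonian is the formal sum $H=\sum_x\tau_xh$, where $h=h^*\in\cA$ is supported in $[-R,R]^d$. There is $\kappa_0>0$ such that, for every $\omega$ and every bond $b=\{x,y\}$,
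\begin{equation}\label{eq:hop}
|\langle\eta^b|H|\eta\rangle|\ge\kappa_0\qquad\text{whenever }\eta_x\ne\eta_y .
\end{equation}
\end{assumption}

This covers \eqref{eq:xxz} with a bounded ergodic field. It also allows magnetic fluxes, longer or correlated hopping, and many-body terms. Some condition like \eqref{eq:hop} is needed, since nothing moves if $H$ is diagonal.

We work on $\Lambda_N:=\{1,\dots,N\}^d$, viewed for the moment as a torus, with a Hamiltonian $H_N=\sum_{x\in\Lambda_N}h_x$. We require $h_x=\tau_xh(\omega)$ whenever $x+[-R,R]^d\subset[1,N]^d$. The other $h_x$ are arbitrary, provided that they are neutral, self-adjoint, uniformly bounded and supported within distance $R$ of $x$, and that $H_N$ satisfies \eqref{eq:hop} on all bonds of $\Lambda_N$. The corresponding generator \eqref{eq:L} is denoted by $L_N$.

Let $\cM$ be the set of measurable profiles $m:[0,1]^d\to[0,1]$, with the weak topology of $L^2$. It is compact and metrizable. We identify $\eta$ with the profile equal to $\eta_x$ on the cube $x/N+(-1/N,0]^d$. A density matrix $\rho$ then defines a probability $\mu[\rho]$ on $\cM$, which gives weight $\langle\eta|\rho|\eta\rangle$ to $\eta$. It is the law of the outcome when all the $n_x$ are measured.

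Let $\nu_\alpha$ be the diagonal state in which the $n_x$ are independent with mean $\alpha$, and let $\chi(\alpha):=\alpha(1-\alpha)$. We define the currents, and a semi-inner product on $\cA$, by
\begin{equation}\label{eq:j}
j_i:=\ii\Big[h,\sum_y y_i\,n_y\Big],\qquad
\lla f,g\rra_\alpha:=\sum_x\bbE\big[\nu_\alpha(f^*\tau_xg)-\nu_\alpha(f^*)\nu_\alpha(\tau_xg)\big].
\end{equation}
The associated Hilbert space is $\cH_\alpha$, with norm $\|\cdot\|_\alpha$. The Green--Kubo matrix is
\begin{equation}\label{eq:GK}
D_{ik}(\alpha):=\frac1{\chi(\alpha)}\lim_{\lambda\downarrow0}\lla j_k,(\lambda-L)^{-1}j_i\rra_\alpha,\qquad 0<\alpha<1,
\end{equation}
where $L$ stands for its closure in $\cH_\alpha$. A \emph{weak solution} of
\begin{equation}\label{eq:pde}
\partial_tm=\nabla\cdot\big(D(m)\nabla m\big)\qquad\text{on }\T^d
\end{equation}
is a continuous curve in $\cM$, with $\nabla m$ square integrable on bounded time intervals, that satisfies the equation in the sense of distributions. Since $\nabla m=0$ almost everywhere on $\{m=0\}\cup\{m=1\}$, the values of $D$ at $0$ and $1$ play no role.

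\begin{theorem}\label{th:main}
Let Assumptions~\ref{ass:dis} and~\ref{ass:H} hold, and let $d\ge1$ and $\gamma>0$.
\begin{enumerate}
\item Formula \eqref{eq:GK} defines a real matrix $D(\alpha)$, continuous on $(0,1)$. There is $C$, independent of $\alpha$ and $\gamma$, such that
\begin{equation}\label{eq:ell}
|D(\alpha)|\le\frac C\gamma,\qquad \xi\cdot D(\alpha)\xi\ge\frac{\gamma\,|\xi|^2}{C(1+\gamma)^2}\quad\text{for all }\xi\in\R^d .
\end{equation}
\item For every $m_0\in\cM$, equation \eqref{eq:pde} has a unique weak solution $(m_t)$ starting from $m_0$. For $\bbP$-almost every $\omega$, every $m_0\in\cM$ and every sequence of initial states such that $\mu[\rho_0^N]\to\delta_{m_0}$, we have
\[
\lim_{N\to\infty}\mu\big[\rho^N_{N^2t}\big]=\delta_{m_t}\qquad\text{for all }t\ge0 .
\]
\end{enumerate}
\end{theorem}

A few comments may help in reading this statement.
\begin{itemize}
\item No local equilibrium is assumed at time zero. The initial states may be pure or entangled, and domain walls are allowed.
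\item The limit is deterministic. By Markov's inequality, the same convergence holds for the solution of \eqref{eq:sse} itself, in probability with respect to the noise.
\item For fermions with $\Delta=0$ and $\omega=0$ in \eqref{eq:xxz}, one has $Lj_i=-2\gamma j_i$ in $\cH_\alpha$ and $\lla j_k,j_i\rra_\alpha=2\chi(\alpha)\delta_{ik}$. We recover the linear heat equation with $D=1/\gamma$.
\end{itemize}

The proof is in Section~\ref{sec:hydro}. We isolate two properties of a sequence of states, collected in Hypothesis~\ref{hyp}, and show that they force the current to equal $-D(m)\nabla m$. We then verify them for time averages of the evolution.

\begin{rem}
Several tools come from classical particle systems \cite{KL}. The use of entropy production follows \cite{GPV}. Writing the current as a gradient, plus a term $Lf$, plus a small error is the non-gradient method of Varadhan \cite{Var} and Quastel \cite{Qua}, and Lemma~\ref{lem:flow} is a dual form of their description of closed forms. Cutoffs in the degree are used in \cite{LY,SVY}. In those works the symmetric part of the generator moves the particles, and its Dirichlet form controls the error. Here that form vanishes on all functions of $\eta$, so we need a decomposition whose error has \emph{no diagonal part at all}. The noise is essential: nothing is claimed for $\gamma=0$.
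\end{rem}

\subsection{On the stationary current}\label{sec:open}
Most simulations concern a chain between two reservoirs. Let $d=1$, view $\Lambda_N$ as a segment, and take $H_N$ as above. Fix $\Gamma>0$ and $\alpha_\pm\in(0,1)$. We add to $L_N$ the terms $\cR_-$ and $\cR_+$, where
\[
\cR_-X:=\Gamma\alpha_-\Big(c_1Xc_1^*-\tfrac12\{c_1c_1^*,X\}\Big)+\Gamma(1-\alpha_-)\Big(c_1^*Xc_1-\tfrac12\{c_1^*c_1,X\}\Big)
\]
and $\cR_+$ is defined likewise with $\alpha_+$ and $c_N$. Since $\cR_-n_1=\Gamma(\alpha_--n_1)$, the current in a stationary state $\rho_N$ is $J_N:=\Gamma(\alpha_--\rho_N(n_1))$. We set $\Phi(\alpha):=\int_0^\alpha D(\beta)\,\dd\beta$.

\begin{theorem}\label{th:fick}
Under Assumptions~\ref{ass:dis} and~\ref{ass:H}, for $\bbP$-almost every $\omega$ and any stationary states $\rho_N$,
\[
\lim_{N\to\infty}NJ_N=\int_{\alpha_+}^{\alpha_-}D(\alpha)\,\dd\alpha\qquad\text{and}\qquad\lim_{N\to\infty}\mu[\rho_N]=\delta_{\bar m},
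\]
where $\Phi(\bar m(u))=(1-u)\Phi(\alpha_-)+u\Phi(\alpha_+)$.
\end{theorem}

Thus the transport coefficient measured between reservoirs coincides with the Green--Kubo one. This theorem is proved in Section~\ref{sec:fick}.

\section{The hydrodynamic limit}\label{sec:hydro}

Throughout, $\|\cdot\|$ is the operator norm and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2([0,1]^d)$. Diagonal operators are identified with functions of $\eta$. Neutral operators with disjoint supports commute for both statistics, so the two cases are treated together.

\subsection{Flips and entropy production}
Set $P_x:=1-2n_x$. The maps $Q_xX:=[n_x,[n_x,X]]=\frac12(X-P_xXP_x)$ are commuting projections. We say that $X$ \emph{flips} $x$ if $Q_xX=X$. Every operator splits as $X=\sum_IX_I$, where $X_I|\eta\rangle$ is a multiple of $|\eta^I\rangle$, and $QX_I=|I|X_I$. The norm of $X_I$ is the largest modulus of its entries, so $\|X_I\|\le\|X\|$. If $X$ is neutral, then $X_I|\eta\rangle=0$ unless $\eta$ fills exactly half of $I$. We write $\Pi X:=X_\emptyset$ and $X^\circ:=X-\Pi X$, and we call $X$ \emph{off-diagonal} if $\Pi X=0$.

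A diagonal operator $v$ is \emph{odd for the bond} $b=\{x,y\}$ if it changes sign when $\eta_x$ and $\eta_y$ are exchanged. It then vanishes where $\eta_x=\eta_y$. The operator $H_b^2$ is diagonal, and it is at least $\kappa_0^2$ where $\eta_x\neq\eta_y$. So we may define
\[
W_bv:=\frac1{2\ii}\,H_b\,(H_b^{-2}v),
\]
with $H_b^{-2}v:=0$ where $\eta_x=\eta_y$. This operator flips exactly the sites of $b$, and
\begin{equation}\label{eq:W}
\Pi AW_bv=\ii[H_b,W_bv]=\tfrac12v-\tfrac12H_b(H_b^{-2}v)H_b=v .
\end{equation}
The same construction applies to $H_N$. This is the only use of \eqref{eq:hop}.

For a density matrix $\rho$ we set $S(\rho):=-\tr\rho\log\rho$ and
\[
\cE_x(\rho):=\big\|\sqrt\rho-P_x\sqrt\rho\,P_x\big\|_{\rm hs}^2,
\]
where $\|\cdot\|_{\rm hs}$ is the Hilbert--Schmidt norm. We also write $|X|_s^2:=\frac12(X^*X+XX^*)$.

\begin{lemma}\label{lem:ent}
If $X$ flips $x$, then
\begin{equation}\label{eq:coh}
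|\rho(X)|^2\le\cE_x(\rho)\,\rho(|X|_s^2).
\end{equation}
If $\rho_t$ is invertible and evolves by \eqref{eq:L} then, whatever $H$ is,
\begin{equation}\label{eq:ent}
\frac{\dd}{\dd t}S(\rho_t)\ge\gamma\sum_x\cE_x(\rho_t).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho^x:=P_x\rho P_x$, $s:=\sqrt\rho$ and $s':=P_xsP_x$. We have $2\rho(X)=\tr((\rho-\rho^x)X)$ and $\rho-\rho^x=(s-s')s+s'(s-s')$. Moreover $\|sX\|_{\rm hs}^2=\rho(XX^*)$ and $\|Xs'\|_{\rm hs}^2=\rho(X^*X)$, because $X^*X$ commutes with $P_x$. The Cauchy--Schwarz inequality gives \eqref{eq:coh}.

The Hamiltonian does not change the entropy, so
\[
\frac{\dd S}{\dd t}=\frac\gamma2\sum_x\tr\big((\rho-\rho^x)\log\rho\big)=\frac\gamma4\sum_x\tr\big((\rho-\rho^x)(\log\rho-\log\rho^x)\big).
\]
Expand each trace in eigenbases of $\rho$ and $\rho^x$, and apply the inequality $(p-q)(\log p-\log q)\ge4(\sqrt p-\sqrt q)^2$ to each pair of eigenvalues. This yields \eqref{eq:ent}.
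\end{proof}

\subsection{A condition on the states}
We treat together the \emph{periodic case}, with $U:=\T^d$, and the \emph{open case} of \S\ref{sec:open}, with $U:=(0,1)$ and with the reservoirs included in $L_N$. By the ergodic theorem and separability, almost every $\omega$ satisfies
\begin{equation}\label{eq:erg}
\lim_{N\to\infty}N^{-d}\sum_{x\in\Lambda_N}q(\theta_x\omega)G(x/N)=\bbE[q]\int G(u)\,\dd u
\end{equation}
for all $q\in C(\Omega)$ and $G\in C([0,1]^d)$. All statements in finite volume refer to such an $\omega$.

\begin{hypothesis}\label{hyp}
The density matrices $\rho_N$ are such that $\mu[\rho_N]$ converges to some $\mu$, and there is a constant $C_0$ with the following properties.
\begin{enumerate}
\item[(a)] There are numbers $\gep_x=\gep_x^N\ge0$, with $\sum_x\gep_x^2\le C_0N^{d-2}$, such that $|\rho_N(X)|^2\le\gep_x^2\,\rho_N(|X|_s^2)$ whenever $X$ flips $x$.
\item[(b)] For every $X$, $|\rho_N(L_NX)|\le C_0N^{-2}\|X\|$.
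\end{enumerate}
\end{hypothesis}

The corrector is constructed in \S\ref{sec:D}. It is combined with Hypothesis~\ref{hyp} in \S\ref{sec:current}, and the hypothesis is checked in \S\ref{sec:proof} and in Section~\ref{sec:fick}.

\subsection{The diffusion matrix}\label{sec:D}
In this subsection we work on $\Z^d$ and fix $\alpha\in(0,1)$. Write $\nabla_kn:=n_{e_k}-n_0$. The admissible correctors form the space
\[
\cD:=\{f\in\cA:\ \Pi Af=-a\cdot\nabla n\ \text{ for some }a=a(f)\in\C^d\}.
\]
It does not depend on $\alpha$, it is closed under adjoints, and it contains all diagonal $f$. Since $\tau_xf=f$ in $\cH_\alpha$, the element $\nabla_kn$ is zero in $\cH_\alpha$. Therefore $L\cD$ lies in $\cH_\alpha^\circ$, the closure of the off-diagonal elements.

\begin{proposition}\label{prop:dense}
The space $L\cD$ is dense in $\cH_\alpha^\circ$.
\end{proposition}

The proof needs some preparation.

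\smallskip\noindent\emph{The degree.}
A \emph{word} $w$ assigns to finitely many sites $x$ one of the letters $c_x$, $c_x^*$, $n_x-\alpha$, with as many $c$ as $c^*$. Its degree $|w|$ is the number of letters. Let $\Xi_w$ be the product of the letters in lexicographic order, normalized by $\nu_\alpha(\Xi_w^*\Xi_w)=1$. These products form an orthonormal basis of the neutral local operators for $\nu_\alpha(f^*g)$. If $\hat f_w(\omega)$ is the coefficient of $\Xi_w$ in $\sum_x\tau_xf$, then
\[
\|f\|_\alpha^2=\sum_{[w]}\bbE|\hat f_w|^2,
\]
where $[w]$ runs over the nonempty words modulo translations. Thus $\cH_\alpha$ is the orthogonal sum of its parts of degree $p\ge1$. The maps $\Pi$ and $Q$ are diagonal in this basis, and $2(1-\Pi)\le Q\le p$ in degree $p$. We call a linear map \emph{banded} if it changes the degree by at most a constant.

The density matrix of $\nu_\alpha$ is a function of the number of particles, so $\nu_\alpha$ is a trace on neutral operators. Hence $\|f^*\|_\alpha=\|f\|_\alpha$, and the matrix $A_{w'w}(\omega)$ of $A$ is antihermitian. At most $C|w|$ terms of $H$ fail to commute with $\Xi_w$. So $A$ is banded and $\sum_{w'}|A_{w'w}|=\sum_{w'}|A_{ww'}|\le C|w|$. For $f$ of degree $p$, the Cauchy--Schwarz inequality and stationarity give
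\begin{equation}\label{eq:graded}
\begin{split}
\|Af\|_\alpha^2&\le Cp\sum_{[w']}\sum_w\bbE\big[|A_{w'w}||\hat f_w|^2\big]\\
&=Cp\sum_{[w]}\sum_{w'}\bbE\big[|A_{w'w}||\hat f_w|^2\big]\le C'p^2\|f\|_\alpha^2 ,
\end{split}
\end{equation}
with constants that may depend on $\alpha$. In particular $L$ extends continuously to the elements of $\cH_\alpha$ of degree at most $p$, and $A$ is antisymmetric on elements of finite degree.

\smallskip\noindent\emph{Anchoring.}
For off-diagonal $f\in\cA$ set $\pi f:=\sum_I\tau_{-\min I}f_I$, where the minimum is lexicographic. We call $f$ \emph{anchored} if $\pi f=f$. An anchored element flips the site $0$, and it has no flip set in common with a nontrivial translate of an anchored element. Since $f=\pi f$ in $\cH_\alpha$, it follows that
\begin{equation}\label{eq:anch}
\|f\|_\alpha^2=\bbE\,\nu_\alpha\big((\pi f)^*\pi f\big)\le C_f\,\chi(\alpha).
\end{equation}
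The inequality holds because the middle term is a polynomial in $\alpha$ that vanishes at $0$ and $1$. We use this polynomial to define $\|f\|_\alpha$ on all of $[0,1]$.

\smallskip\noindent\emph{Flows.}
Let $\cV$ be the space of $v=(v_1,\dots,v_d)$, where $v_i\in\cA$ is odd for $b_i:=\{0,e_i\}$. We give it the squared norm $\sum_i\bbE\nu_\alpha(|v_i|^2)$. Its completion $\overline\cV$ is also graded by the degree. We call $v\in\overline\cV$ \emph{divergence free} if
\begin{equation}\label{eq:divfree}
\sum_i\lla\varphi,v_i\rra_\alpha=0\qquad\text{for all diagonal }\varphi\in\cA .
\end{equation}
The left side is continuous in $v$, since only the translates of $\varphi$ that involve $b_i$ contribute. If $v$ is divergence free, so is its component of each degree.

Write $g\sim g'$ if $g-g'$ is a finite sum of terms $\tau_xz-z$, where each $z\in\cA$ is odd for some bond $b$. By \eqref{eq:W}, such a term is the image under $\Pi A$ of $\tau_xW_bz-W_bz$, which is zero in $\cH_\alpha$. Therefore
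\begin{equation}\label{eq:rep}
\text{if $\Pi Af\sim-a\cdot\nabla n$, then $f$ equals in $\cH_\alpha$ an element of $\cD$.}
\end{equation}
Let $\cC$ be the space of $v\in\cV$ such that $\sum_iv_i\sim-a\cdot\nabla n$ for some $a\in\C^d$. The next lemma does not involve $H$, and it is proved in Appendix~\ref{app:flow}.

\begin{lemma}\label{lem:flow}
Every divergence free $v\in\overline\cV$ of degree $p$ is a limit of elements of $\cC$ of degree $p$.
\end{lemma}

We pass from flows to operators by $Wv:=\sum_iW_{b_i}v_i$, which is anchored. By \eqref{eq:anch}, $W$ extends to a bounded banded map $\overline\cV\to\cH_\alpha^\circ$. We also need a map in the other direction.

\begin{lemma}\label{lem:B}
There is a bounded banded map $B:\cH_\alpha^\circ\to\overline\cV$ such that $BW=1$ and such that, for anchored $f\in\cA$, we have $Bf\in\cV$ and $\Pi Af\sim\sum_i(Bf)_i$.
\end{lemma}

\begin{proof}
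For anchored $f$ we have $\Pi Af=\ii\sum_I(H_If_I-f_IH_I)$, where $I$ runs over a finite family that does not depend on $f$. The operator $g:=H_If_I$ is diagonal, and $f_IH_I$ is the function $\eta\mapsto g(\eta^I)$. Split $g$ into pieces according to the restriction of $\eta$ to $I$, which is half filled. For each piece $g'$ fix an involution $s$ of $I$ that exchanges the occupied sites with the empty ones, and let it act on configurations. Then $g'(\eta^I)=g'(s\eta)$ for every $\eta$.

Write $s=s_1\cdots s_\ell$ as a product of transpositions across bonds, with $\ell=1$ if $I$ is a bond. Set $g_0:=g'$ and $g_k:=g_{k-1}\circ s_k$. Then
\[
\ii(g'-g'\circ s)=\sum_{k=1}^\ell\ii(g_{k-1}-g_{k-1}\circ s_k),
\]
and the $k$-th term is odd for the bond of $s_k$. Translate each term so that its bond becomes one of the $b_i$, and let $(Bf)_i$ be the sum of the terms sent to $b_i$.

By construction $\Pi Af\sim\sum_i(Bf)_i$, and $BW=1$ by \eqref{eq:W}. We have used a fixed number of operations of four kinds: taking a component $f_I$, multiplying on the left by a fixed local operator, permuting sites in a function of $\eta$, and translating. Each of them is banded, and bounded for the norm $(\bbE\nu_\alpha(f^*f))^{1/2}$.
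\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $z\in\cH_\alpha^\circ$ be orthogonal to $L\cD$. For diagonal $\varphi$ and anchored $f$ we have
\[
\lla L\varphi,f\rra_\alpha=-\lla\varphi,\Pi Af\rra_\alpha=-\sum_i\lla\varphi,(Bf)_i\rra_\alpha .
\]
Letting $f$ tend to $z$, we see that $Bz$ is divergence free.

For $M>1$ let $\zeta$ multiply the part of degree $p$ by $\zeta(p):=(1-\log p/\log M)_+$, both in $\cH_\alpha$ and in $\overline\cV$. Set
\[
z_M:=W\zeta Bz+(1-WB)\zeta z=\zeta z+W(\zeta B-B\zeta)z .
\]
By Lemma~\ref{lem:flow}, $z_M$ is a limit of elements $f=Wv+(1-WB)f'$ of bounded degree, where $v\in\cC$ and $f'\in\cA$ is anchored. These satisfy $Bf=v$, so they are represented in $\cD$ by Lemma~\ref{lem:B} and \eqref{eq:rep}. Since $L$ is continuous in bounded degree, $\lla z,Lz_M\rra_\alpha=0$. This reads
\begin{equation}\label{eq:cut}
\gamma\lla z,Q\zeta z\rra_\alpha=\Re\lla z,A\zeta z\rra_\alpha+\Re\lla z,LW(\zeta B-B\zeta)z\rra_\alpha .
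\end{equation}

When $|p-p'|$ is bounded we have $|\zeta(p)-\zeta(p')|\le C/(p\log M)$. So $\zeta B-B\zeta$ has norm at most $C/(p\log M)$ in degree $p$. By \eqref{eq:graded}, the banded map $LW(\zeta B-B\zeta)$ has norm at most $C/\log M$. Next, let $z^p$ be the component of $z$ of degree $p$. Antisymmetry gives
\[
\Re\lla z,A\zeta z\rra_\alpha=\frac12\sum_{p,p'}\big(\zeta(p')-\zeta(p)\big)\Re\lla z^p,Az^{p'}\rra_\alpha ,
\]
and by \eqref{eq:graded} this is at most $C\|z\|_\alpha^2/\log M$ in absolute value. Hence the right side of \eqref{eq:cut} tends to zero as $M\to\infty$. The left side is at least $2\gamma\lla z,\zeta z\rra_\alpha$, which tends to $2\gamma\|z\|_\alpha^2$. Therefore $z=0$.
\end{proof}

\begin{proposition}\label{prop:D}
Part (1) of Theorem~\ref{th:main} holds. Moreover there is $C$ such that, for all $f\in\cD$, $\alpha\in(0,1)$ and $i,k$,
\begin{equation}\label{eq:stab}
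|D_{ik}(\alpha)-a_k(f)|\le\frac{C}{\gamma\sqrt{\chi(\alpha)}}\,\|j_i+Lf\|_\alpha .
\end{equation}
\end{proposition}

\begin{proof}
In this proof the constants depend neither on $\alpha$ nor on $\gamma$. Let $f\in\cD$, and let $Y:=\sum_yy_kn_y$, the sum running over a large box. Then $\nu_\alpha(YAf)=\nu_\alpha(Y\,\Pi Af)=-\chi(\alpha)a_k(f)$. On the other hand $\nu_\alpha(YAf)=-\nu_\alpha((AY)f)$. By neutrality, $AY$ is the sum of the $\tau_xj_k$ over the interior of the box, plus off-diagonal terms far from the support of $f$. The $j_k$ are self-adjoint and off-diagonal, and we obtain
\begin{equation}\label{eq:a}
\chi(\alpha)\,a_k(f)=\lla j_k,f^\circ\rra_\alpha .
\end{equation}
Since $Lf\in\cH_\alpha^\circ$, we also have
\begin{equation}\label{eq:coer}
2\gamma\|f^\circ\|_\alpha^2\le-\Re\lla f,Lf\rra_\alpha=-\Re\lla f^\circ,Lf\rra_\alpha .
\end{equation}
Thus $2\gamma\|f^\circ\|_\alpha\le\|Lf\|_\alpha$. With \eqref{eq:anch}, this gives $|a(f)|\le C\gamma^{-1}\chi(\alpha)^{-1/2}\|Lf\|_\alpha$.

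By Proposition~\ref{prop:dense} there are $f_l\in\cD$ with $Lf_l\to-j_i$ in $\cH_\alpha$. We may take them self-adjoint, so that $a(f_l)$ is real. By the last bounds, $f_l^\circ$ and $a(f_l)$ converge. For the moment, define $D_{ik}(\alpha):=\lim_la_k(f_l)$. Applying the bound on $a$ to $f-f_l$ gives \eqref{eq:stab}. The choice $f=0$ gives the upper bound in \eqref{eq:ell}. The right side of \eqref{eq:stab} is continuous in $\alpha$ and can be made small at any given $\alpha$, so $D$ is continuous.

For the lower bound, take $\xi\in\R^d$ and $f_l\in\cD$ with $Lf_l\to-\xi\cdot j$, and let $g:=\lim f_l^\circ$. From \eqref{eq:a} and \eqref{eq:coer} we get $\chi(\alpha)\,\xi\cdot D(\alpha)\xi\ge2\gamma\|g\|_\alpha^2$. The element $f_\xi:=-\sum_k\xi_kW_{b_k}\nabla_kn$ belongs to $\cD$, with $a(f_\xi)=\xi$. Moreover $(A+\gamma Q)f_\xi$ equals $(Af_\xi)^\circ+2\gamma f_\xi$ in $\cH_\alpha$. Hence, by \eqref{eq:a} and \eqref{eq:anch},
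\[
\chi(\alpha)|\xi|^2=-\lim_l\lla f_\xi,Lf_l\rra_\alpha=\lla(A+\gamma Q)f_\xi,g\rra_\alpha\le C(1+\gamma)\sqrt{\chi(\alpha)}\,|\xi|\,\|g\|_\alpha .
\]
This proves the lower bound in \eqref{eq:ell}.

It remains to obtain \eqref{eq:GK}. The operator $L$ is densely defined and dissipative, hence closable. If $z$ is orthogonal to $(\lambda-L)\cA$, then
\[
0=\Re\lla z,(\lambda-L)\zeta z\rra_\alpha\ge\lambda\lla z,\zeta z\rra_\alpha-O(1/\log M)
\]
as in the previous proof, so $z=0$. Therefore the resolvent exists for $\lambda>0$. Given $f\in\cD$, put $r:=j_i+Lf\in\cH_\alpha^\circ$ and $z:=(\lambda-L)^{-1}j_i-f$. Then $(\lambda-L)z=r-\lambda f$, whence
\[
\lambda\|z\|_\alpha^2+2\gamma\|z^\circ\|_\alpha^2\le\|r\|_\alpha\|z^\circ\|_\alpha+\lambda\|f\|_\alpha\|z\|_\alpha .
\]
It follows that $\limsup_{\lambda\downarrow0}\|z^\circ\|_\alpha\le\|r\|_\alpha/(2\gamma)$. By \eqref{eq:a},
\[
\lla j_k,(\lambda-L)^{-1}j_i\rra_\alpha=\chi(\alpha)a_k(f)+\lla j_k,z^\circ\rra_\alpha .
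\]
We get \eqref{eq:GK} by letting first $\lambda\to0$ and then $\|r\|_\alpha\to0$.
\end{proof}

\subsection{The macroscopic current}\label{sec:current}
A \emph{test function} is a real element of $C_c^\infty(U)$. A \emph{cylinder function} has the form $F(m)=\varphi(\langle m,G_1\rangle,\dots,\langle m,G_l\rangle)$, where $\varphi$ is smooth and real and the $G_k$ are test functions. We also view $F$ as a diagonal operator. A \emph{test field} $\Psi(u,m)$ is a finite sum of products $G(u)F(m)$, and $\Psi_x$ denotes the diagonal operator $\Psi(x/N,\cdot)$. The field is \emph{interior} if the factors $G$ have compact support in $(0,1)^d$. Interior test fields form an algebra that is dense in $\mathbb L^2:=L^2(\dd u\,\mu(\dd m))$. The symbol $\iint$ stands for integration against $\dd u\,\mu(\dd m)$.

The currents in finite volume are $j_{x,i}:=\ii[h_x,\sum_y(y-x)_in_y]$, where $y-x$ is the shortest displacement. Away from the boundary of $\Lambda_N$ they equal $\tau_xj_i$.

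\begin{theorem}\label{th:current}
Under Hypothesis~\ref{hyp}, $\mu$ is concentrated on $H^1(U)$ and $\nabla m\in\mathbb L^2$. For every test field $\Psi$,
\[
\lim_{N\to\infty}N^{1-d}\sum_x\rho_N(j_{x,i}\Psi_x)=-\iint\sum_kD_{ik}(m)\,\partial_km\;\Psi .
\]
\end{theorem}

We first collect some estimates. Hypothesis~\ref{hyp}(a) implies
\begin{equation}\label{eq:sum}
\sum_x\gep_x\le CN^{d-1}.
\end{equation}
Rearranging the particles in a set of bounded diameter changes a cylinder function $F$ by $O(N^{-d-1})$. So if $f$ is neutral and its support has bounded diameter, then
\begin{equation}\label{eq:comm}
\|[f,F]\|\le C\|f\|N^{-d-1}.
\end{equation}
Suppose that the $g_x$ are neutral, off-diagonal, uniformly bounded and supported within a bounded distance of $x$. Each $(g_x)_I\Psi_x$ flips a site close to $x$, and $|(g_x)_I\Psi_x|_s^2\le C\Psi_x^2+o(1)$ by \eqref{eq:comm}. Hypothesis~\ref{hyp}(a) and the Cauchy--Schwarz inequality then give
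\begin{equation}\label{eq:L2}
\limsup_{N\to\infty}\Big|N^{1-d}\sum_x\rho_N(g_x\Psi_x)\Big|\le C\|\Psi\|_{\mathbb L^2},
\end{equation}
with $C$ independent of $\Psi$.

\begin{lemma}\label{lem:gen}
Let $F$ be a cylinder function, and let $f$ be neutral and supported on at most $\ell$ sites. For large $N$, $|\rho_N((L_Nf)F)|\le C(\ell,F)\|f\|N^{-2}$.
\end{lemma}

\begin{proof}
The operator $F$ commutes with all the $n_x$. In the open case it also commutes with $c_1$ and $c_N$ for large $N$. Hence
\[
(L_Nf)F=L_N(fF)-\ii\sum_yf[h_y,F].
\]
Hypothesis~\ref{hyp}(b) bounds the first term. The boundedly many $y$ within distance $R$ of the support of $f$ contribute $O(\|f\|N^{-d-1})$, by \eqref{eq:comm}. For any other $y$, each nonzero operator $f[h_y,F]_I$ flips a site within distance $R$ of $y$. These terms contribute at most $C\|f\|N^{-d-1}\sum_x\gep_x$, and we conclude by \eqref{eq:sum}.
\end{proof}

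The dephasing and the reservoirs commute with $\Pi$. So for $v$ odd for a bond $b$ of $\Lambda_N$, identity \eqref{eq:W} becomes
\begin{equation}\label{eq:move}
v=L_NW_bv-(L_NW_bv)^\circ .
\end{equation}
This lets us move particles one at a time, which gives local equilibrium.

\begin{lemma}\label{lem:loc}
For every $f\in\cA$ and every interior test field $\Psi$,
\[
\lim_{N\to\infty}N^{-d}\sum_x\rho_N\big((\tau_xf)\Psi_x\big)=\iint\bbE\nu_{m(u)}(f)\,\Psi .
\]
\end{lemma}

\begin{proof}
The off-diagonal part of $f$ contributes $O(1/N)$, by \eqref{eq:sum}. By linearity we may assume that $\Psi=GF$ and $f=q(\omega)n_V$, where $n_V:=\prod_{y\in V}n_y$ and $|V|=p$. Fix a small $\delta>0$ and let $K:=[-\delta N,\delta N]^d\cap\Z^d$. All sums over $x$ are restricted to $G(x/N)\neq0$, so that $x+K\subset\Lambda_N$.

Suppose that two $p$-element sets $V_1,V_2\subset K$ differ by the move of one point across a bond. Then $n_{x+V_1}-n_{x+V_2}$ is odd for a bond. For this function, both terms in \eqref{eq:move} are bounded and supported within distance $4R$ of $x+(V_1\cup V_2)$. Lemma~\ref{lem:gen}, Hypothesis~\ref{hyp}(a) and \eqref{eq:sum} yield
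\[
N^{-d}\sum_x\big|\rho_N\big((n_{x+V_1}-n_{x+V_2})F\big)\big|\le C(p,F)/N .
\]
Any $p$-element set $V'\subset K$ can be reached from $V$ in at most $Cp\delta N$ such moves. So we may replace $n_{x+V}$ by the average of $n_{x+V'}$ over all $V'$, with a total error $O(\delta)$.

This average equals $m^\delta(x/N)^p+o(1)$, where $m^\delta(u)$ is the mean of the profile over $u+[-\delta,\delta]^d$. The functions $u\mapsto\int m^\delta(u)^pF(m)\,\mu[\rho_N](\dd m)$ are equicontinuous, so they converge uniformly on the support of $G$. By \eqref{eq:erg}, the modified sum tends to $\bbE[q]\iint(m^\delta)^p\,\Psi$. We conclude by letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:current}]
Summation by parts shows that
\[
\lim_{N\to\infty}N^{1-d}\sum_xG(x/N)\,\rho_N\big((n_{x+e_k}-n_x)F\big)=-\int\langle m,\partial_kG\rangle F(m)\,\mu(\dd m).
\]
By \eqref{eq:move}, Lemma~\ref{lem:gen} and \eqref{eq:L2}, the resulting linear functional of the test field is bounded on $\mathbb L^2$. The element of $\mathbb L^2$ that represents it is, for $\mu$-almost every $m$, the weak derivative $\partial_km$. This proves the first claim.

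Fix $i$. By \eqref{eq:L2} and separability, every subsequence has a further subsequence along which
\[
N^{1-d}\sum_x\rho_N(j_{x,i}\Psi_x)\longrightarrow\iint J\,\Psi\qquad\text{for all test fields }\Psi,
\]
for some $J\in\mathbb L^2$. It suffices to identify $J$.

Let $\delta>0$. By Proposition~\ref{prop:dense}, \eqref{eq:anch} and compactness, there are a finite partition of $[0,1]$ into intervals $K_l$ and elements $f_l\in\cD$ such that
\[
r_l:=j_i+(Lf_l)^\circ\qquad\text{satisfies}\qquad\|r_l\|_\beta\le\delta\quad\text{for all }\beta\in K_l .
\]
Near $0$ and $1$ we simply take $f_l=0$. In $\cA$ we have the exact identity
\[
j_i+a(f_l)\cdot\nabla n=r_l-Lf_l .
\]
Take interior test fields $\Psi^l$. Translate the identity by $x$, multiply it on the right by $\Psi^l_x$, apply $N^{1-d}\rho_N$ and sum over $x$ and $l$. The terms $Lf_l$ contribute $O(1/N)$, by Lemma~\ref{lem:gen}. Replacing $r_l$ by $\pi r_l$ shifts the argument of $\Psi^l$ by $O(1/N)$ in each flip component, and this also costs $O(1/N)$, by \eqref{eq:sum}.

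We are left with $N^{1-d}\sum_x\rho_N(X_x)$, where $X_x:=\sum_l(\tau_x\pi r_l)\Psi_x^l$ flips $x$. By Hypothesis~\ref{hyp}(a), its squared modulus is at most $C_0N^{-d}\sum_x\rho_N(|X_x|_s^2)$. Expand $|X_x|_s^2$, move the test fields to the right by \eqref{eq:comm}, and apply Lemma~\ref{lem:loc}. In view of \eqref{eq:anch}, the result is
\begin{equation}\label{eq:key}
\Big|\iint\sum_l\big(J+a(f_l)\cdot\nabla m\big)\Psi^l\Big|^2\le C_0\iint\Big\|\sum_l\Psi^l(u,m)\,r_l\Big\|_{m(u)}^2 .
\end{equation}

Both sides of \eqref{eq:key} are continuous in $\Psi^l\in\mathbb L^2$. We may therefore take $\Psi^l=\Psi\,\mathbf 1_{\{m(u)\in K_l\}}$, with any real $\Psi\in\mathbb L^2$. Setting $a^\delta(\beta):=a(f_l)$ for $\beta\in K_l$, we obtain
\[
\|J+a^\delta(m)\cdot\nabla m\|_{\mathbb L^2}\le C\delta .
\]
By \eqref{eq:stab}, $a_k^\delta(\beta)\to D_{ik}(\beta)$ as $\delta\to0$, for every $\beta\in(0,1)$. Where $m\in\{0,1\}$ we have $\nabla m=0$ almost everywhere. Hence $J=-\sum_kD_{ik}(m)\partial_km$.
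\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:proof}
Part (1) is contained in Proposition~\ref{prop:D}, and uniqueness of weak solutions is proved in Appendix~\ref{app:uniq}. We now prove existence and convergence.

The entropy lies between $0$ and $N^d\log2$, so \eqref{eq:ent} gives
\begin{equation}\label{eq:budget}
\int_0^\infty\sum_x\cE_x\big(\rho^N_{N^2t}\big)\,\dd t\le\frac{\log2}{\gamma}\,N^{d-2}.
\end{equation}
If $\rho_0^N$ is not invertible, mix it with a small multiple of the identity, which is stationary, and pass to the limit.

For a cylinder function $F$ let $F'(u,m):=\sum_k\partial_k\varphi\,G_k(u)$ be its functional derivative, which is a test field. The entries of $[h_x,F]$ are $\langle\eta'|h_x|\eta\rangle(F(\eta)-F(\eta'))$. A Taylor expansion and the neutrality of $h_x$ give
\begin{equation}\label{eq:LF}
N^2L_NF=N^{1-d}\sum_{x,i}j_{x,i}\,(\partial_iF')_x+N^{-d}\sum_xg_x ,
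\end{equation}
where the $g_x$ are uniformly bounded and off-diagonal, and their flip sets lie within distance $R$ of $x$.

Let $\mu_t^N:=\mu[\rho^N_{N^2t}]$. By \eqref{eq:LF}, \eqref{eq:coh} and \eqref{eq:budget}, we have $|\mu_t^N(F)-\mu_s^N(F)|\le C|t-s|^{1/2}$. Cylinder functions are dense in $C(\cM)$. So every subsequence has a further subsequence along which $\mu_t^N\to\mu_t$ for all $t$, where $\mu_t$ is weakly continuous and $\mu_0=\delta_{m_0}$.

Fix $s<t$ and set
\[
\rho_N:=\frac1{t-s}\int_s^t\rho^N_{N^2t'}\,\dd t' .
\]
These states satisfy Hypothesis~\ref{hyp}, with $\mu$ the average of the $\mu_{t'}$. Indeed (a) follows from \eqref{eq:coh}, \eqref{eq:budget} and the Cauchy--Schwarz inequality in time. Property (b) holds because $N^2(t-s)\rho_N(L_NX)=\rho^N_{N^2t}(X)-\rho^N_{N^2s}(X)$. The last term in \eqref{eq:LF} has expectation $O(1/N)$, so Theorem~\ref{th:current} gives
\begin{equation}\label{eq:liou}
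\mu_t(F)-\mu_s(F)=\int_s^t\!\!\int\sum_{i,k}\big\langle\partial_i\partial_kF'(\cdot,m),\Phi_{ik}(m)\big\rangle\,\mu_{t'}(\dd m)\,\dd t',
\end{equation}
where $\Phi_{ik}(\alpha):=\int_0^\alpha D_{ik}$. It also gives, for every $T$,
\begin{equation}\label{eq:energy}
\int_0^T\!\!\int\|\nabla m\|_{L^2}^2\,\mu_t(\dd m)\,\dd t<\infty .
\end{equation}

The quantum evolution provides laws at single times only. To recover paths we use the superposition principle \cite[Theorem~7.1]{AT}, which states the following. Let $(\mu_t)_{t\le T}$ be a weakly continuous family of probabilities on $\R^{\mathbb N}$. Suppose that it solves the continuity equation, tested on smooth functions of finitely many coordinates, for a Borel vector field whose components are integrable against $\mu_t\,\dd t$. Then the $\mu_t$ are the marginals of a probability carried by the integral curves of that field.

Embed $\cM$ as a compact subset of $\R^{\mathbb N}$ through its real Fourier coefficients. Then \eqref{eq:liou} is such a continuity equation, with bounded components. The integral curves in $\cM$ are the distributional solutions of \eqref{eq:pde}. Almost every curve stays in $\cM$, starts at $m_0$, and is a weak solution by \eqref{eq:energy}. Thus a weak solution exists. By uniqueness $\mu_t=\delta_{m_t}$, whatever the subsequence.\qed

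\section{The stationary current}\label{sec:fick}

\subsection{Entropy balance}
Let $\rho_N$ be stationary in the open case. Then Hypothesis~\ref{hyp}(b) is trivial, and (a) follows from \eqref{eq:coh} and the next lemma.

\begin{lemma}\label{lem:ness}
We have $(N-1)J_N=\sum_x\rho_N(j_{x,1})$ and $\sum_x\cE_x(\rho_N)\le C/N$.
\end{lemma}

\begin{proof}
Stationarity applied to $\sum_xn_x$ gives $\rho_N(\cR_+n_N)=-J_N$. Applied to $\sum_xx\,n_x$, it then gives the identity.

Let $\lambda_\pm:=\log(\alpha_\pm/(1-\alpha_\pm))$. The semigroup generated by $\cR_-$ preserves $\nu_{\alpha_-}$, whose density matrix is proportional to $\exp(\lambda_-\sum_xn_x)$. Relative entropy does not increase under completely positive trace preserving maps \cite{Lin}. Differentiating at time zero, as in \cite{Spo}, we find that $\cR_-$ contributes at least $-\lambda_-\rho(\cR_-n_1)$ to $\dd S/\dd t$ at any invertible $\rho$. The same holds for $\cR_+$. With \eqref{eq:ent}, we get
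\[
\frac{\dd}{\dd t}S(\rho_t)\ge\gamma\sum_x\cE_x(\rho_t)-\lambda_-\rho_t(\cR_-n_1)-\lambda_+\rho_t(\cR_+n_N).
\]
Invertible states remain invertible. Integrate over $[0,1]$ and let the initial state tend to $\rho_N$. This yields $\gamma\sum_x\cE_x(\rho_N)\le(\lambda_--\lambda_+)J_N$. On the other hand, the identity and \eqref{eq:coh} give $|J_N|\le C(N^{-1}\sum_x\cE_x(\rho_N))^{1/2}$. The two inequalities together prove the bound.
\end{proof}

\subsection{Proof of Theorem~\ref{th:fick}}
Pass to a subsequence along which $\mu[\rho_N]\to\mu$. By Theorem~\ref{th:current}, $\mu$ is carried by $H^1(0,1)$, so $m(0)$ and $m(1)$ are defined. We first identify these values.

Let $F$ be a cylinder function. The operator $L_Nn_1$ equals $\Gamma(\alpha_--n_1)$ plus an off-diagonal local term. Since $\gep_x\le CN^{-1/2}$, Lemma~\ref{lem:gen} gives $\rho_N((n_1-\alpha_-)F)\to0$. Next apply \eqref{eq:move} and Lemma~\ref{lem:gen} to $n_{y+1}-n_y$, and sum over $y<x$. For $x\le\delta N$ we get
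\[
|\rho_N((n_x-n_1)F)|\le\frac CN+C\sum_{y\le\delta N+4R}\gep_y\le C\sqrt\delta+o(1).
\]
Average over $x\le\delta N$, then let $N\to\infty$ and $\delta\to0$. This gives $\int(m(0)-\alpha_-)F\,\dd\mu=0$ for all $F$. Hence $m(0)=\alpha_-$ almost surely, and likewise $m(1)=\alpha_+$.

For a test function $G$, Lemma~\ref{lem:ness} and \eqref{eq:coh} imply
\[
\limsup_{N\to\infty}\Big|(N-1)J_N-\sum_xG(x/N)\rho_N(j_{x,1})\Big|\le C\|1-G\|_{L^2}.
\]
Apply Theorem~\ref{th:current} and let $G\to1$ in $L^2$. We obtain
\[
\lim_{N\to\infty}NJ_N=-\iint\partial_u\Phi(m)=\Phi(\alpha_-)-\Phi(\alpha_+).
\]

Finally take $F(m)=\frac12\langle m-\bar m,G\rangle^2$. The reservoirs do not act on $F$, so \eqref{eq:LF} still holds. Stationarity and Theorem~\ref{th:current} give
\[
\int\langle m-\bar m,G\rangle\,\big\langle\partial_uG,\partial_u\big(\Phi(m)-\Phi(\bar m)\big)\big\rangle\,\mu(\dd m)=0,
\]
where we used that $\Phi(\bar m)$ is affine. By density this holds for all $G\in H_0^1(0,1)$. Choose $G(u)=\sin(\pi ku)$ and integrate by parts, noting that $\Phi(m)-\Phi(\bar m)$ vanishes at both ends. Dividing by $k^2$ and summing over $k\ge1$, we find
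\[
\int\big\langle m-\bar m,\Phi(m)-\Phi(\bar m)\big\rangle\,\mu(\dd m)=0 .
\]
Since $\Phi$ is strictly increasing, $\mu=\delta_{\bar m}$. Neither limit depends on the subsequence.\qed

\appendix

\section{Divergence free flows}\label{app:flow}

We prove Lemma~\ref{lem:flow}. Let $\mathsf X$ be the graph whose vertices are the $p$-element subsets of $\Z^d$, two of them being adjacent if they differ by the move of one point across a bond. Let $\mathsf Y:=(\Z^d)^p$, with its nearest neighbor edges. The group $\Z^d$ acts on both graphs by translating all the points. A \emph{flow} on either graph is an antisymmetric function $\vartheta_\omega$ of the oriented edges that is covariant, meaning that $\vartheta_\omega(e+x)=\vartheta_{\theta_x\omega}(e)$. Its squared norm is the sum of $\bbE|\vartheta(e)|^2$ over the edges modulo translations.

Put $\Xi_V:=\prod_{y\in V}\big((n_y-\alpha)/\sqrt{\chi(\alpha)}\big)$. The formula
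\[
v_i=\sum_{Z\cap b_i=\emptyset,\ |Z|=p-1}\vartheta\big(Z\cup\{0\},Z\cup\{e_i\}\big)\,\big(\Xi_{Z\cup\{0\}}-\Xi_{Z\cup\{e_i\}}\big)
\]
identifies the flows of finite norm on $\mathsf X$ with the part of degree $p$ of $\overline\cV$, up to a factor $\sqrt2$ in the norm. Taking $\varphi=q(\omega)\Xi_V$ in \eqref{eq:divfree} and using stationarity, we see that $v$ is divergence free if and only if $\sum_{V'}\vartheta(V,V')=0$ almost surely, for every $V$.

A \emph{cycle} is a flow of the form $\sum_xq(\theta_x\omega)\mathbf 1_{\ell+x}$, where $q\in C(\Omega)$ and $\mathbf 1_\ell$ is the unit flow along a finite closed path $\ell$. A cycle on $\mathsf X$ belongs to $\cC$. Indeed, if the path is $(V_k)_k$, then each $q\,(\Xi_{V_k}-\Xi_{V_{k+1}})$ is odd for a bond, and so
\[
\sum_iv_i\sim\sum_kq\,(\Xi_{V_k}-\Xi_{V_{k+1}})=0 .
\]
For $p=1$ the constant deterministic flows also belong to $\cC$.

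Now let $\vartheta$ be divergence free on $\mathsf X$. Lift it to $\mathsf Y$ by labeling the points, and give the value zero to every edge with an endpoint in which two points coincide. The lifted flow $\tilde\vartheta$ is divergence free. For each of the $dp$ coordinate directions $k$ of $\mathsf Y$, set $\tilde\vartheta_k(y):=\tilde\vartheta(y,y+e_k)$. The unit shifts of $\mathsf Y$ act as commuting unitaries on the covariant functions of finite norm. Let $\partial_k$ be the $k$-th shift minus the identity, and let $\mathsf K:=\sum_k\partial_k^*\partial_k$. Then $\sum_k\partial_k^*\tilde\vartheta_k=0$. Therefore, for $\lambda>0$,
\[
\psi_{kl}:=(\lambda+\mathsf K)^{-1}(\partial_l\tilde\vartheta_k-\partial_k\tilde\vartheta_l)\qquad\text{satisfies}\qquad\sum_l\partial_l^*\psi_{kl}=(\lambda+\mathsf K)^{-1}\mathsf K\tilde\vartheta_k .
\]
As $\lambda\to0$, the last expression tends to $\tilde\vartheta_k$ minus its projection on $\ker\mathsf K$. This kernel is trivial for $p\ge2$, because $\mathsf Y/\Z^d$ is infinite. For $p=1$ it consists of the constants, by ergodicity.

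Approximate the antisymmetric array $\psi$ by arrays that are continuous in $\omega$ and finitely supported modulo translations. For these, $(\sum_l\partial_l^*\psi_{kl})_k$ is a finite sum of cycles around unit squares. This proves the lemma for $p=1$, where $\mathsf X=\mathsf Y$. For $p\ge2$ it shows that $\tilde\vartheta$ is a limit of finite sums of cycles on $\mathsf Y$.

It remains to return to $\mathsf X$. Given $y\in\mathsf Y$, place its points in order, each on the first free site among $y_k,y_k+e_1,y_k+2e_1,\dots$, and call the resulting set $V(y)$. No point is displaced by more than $p$. If $y$ and $y'$ are neighbors, then $V(y)$ and $V(y')$ are at bounded distance in $\mathsf X$, because exchanging two sites at lattice distance $\ell$ takes fewer than $2\ell$ exchanges across bonds. Choose a shortest path between them, consistently with translations, and route along it the flow through the edge $(y,y')$. Each edge of $\mathsf X$ is used by boundedly many edges of $\mathsf Y$, so this defines a bounded map on flows. It sends cycles to cycles, and it sends $\tilde\vartheta$ to $p!\,\vartheta$. Hence $\vartheta$ is a limit of elements of $\cC$ of degree $p$.\qed

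\section{Uniqueness of weak solutions}\label{app:uniq}

The matrix $D$ is only known to be continuous and bounded on $(0,1)$. Uniqueness follows from the doubling of variables for anisotropic equations \cite{CK,CP}. We include the argument, which is short in our setting.

Equation \eqref{eq:pde} reads $\partial_tm=\sum_{i,k}\partial_i\partial_k\Phi_{ik}(m)$, so we may replace $D$ by its symmetric part. Write this part as $\sigma^2$, with $\sigma$ symmetric and positive. Let $\kappa$ be a smooth probability density supported in $[0,\delta]$, and let $\Theta''=\kappa$ with $\Theta=0$ on $(-\infty,0]$. Take two weak solutions $m$ and $m'$, and a smooth probability density $\varphi$ on $\T^d$. Below, $m$ is evaluated at $u$, $m'$ at $u'$ and $\varphi$ at $u-u'$, and unmarked integrals are over $(u,u')\in\T^{2d}$. Then
\begin{equation}\label{eq:dbl}
\begin{split}
\frac{\dd}{\dd t}\int\Theta(m-m')\varphi={}&-\int\kappa(m-m')\big(|\sigma(m)\nabla m|^2+|\sigma(m')\nabla m'|^2\big)\varphi\\
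&-\int\Theta'(m-m')\big(\sigma(m)^2\nabla m+\sigma(m')^2\nabla m'\big)\cdot\nabla\varphi .
\end{split}
\end{equation}
For a bounded matrix function $g(\alpha,\beta)$ define
\[
T[g]:=\int_0^{m}\dd\alpha\int_{m'}^1\dd\beta\;\kappa(\alpha-\beta)\,g(\alpha,\beta).
\]
By the chain rule and an integration by parts, the second term in \eqref{eq:dbl} equals $\int T[\sigma(\alpha)^2+\sigma(\beta)^2]:\nabla^2\varphi$. The first term is at most
\[
-2\int\kappa(m-m')\,\big(\sigma(m)\nabla m\big)\cdot\big(\sigma(m')\nabla m'\big)\,\varphi=-2\int T[\sigma(\alpha)\sigma(\beta)]:\nabla^2\varphi ,
\]
where we integrated by parts once in $u$ and once in $u'$. The Hessian $\nabla^2\varphi$ is symmetric, so \eqref{eq:dbl} is bounded above by
\[
\int T\big[(\sigma(\alpha)-\sigma(\beta))^2\big]:\nabla^2\varphi\le C_\varphi\int_0^1\!\!\int_0^1\kappa(\alpha-\beta)\,|\sigma(\alpha)-\sigma(\beta)|^2\,\dd\alpha\,\dd\beta .
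\]
The last expression tends to zero with $\delta$. Integrate in time, let $\delta\to0$, and then let $\varphi$ tend to a Dirac mass. We obtain $\int_{\T^d}(m_t-m_t')_+\le\int_{\T^d}(m_0-m_0')_+$, and uniqueness follows.\qed

\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio and D. Trevisan, Well-posedness of Lagrangian flows and continuity equations in metric measure spaces, \emph{Anal. PDE} 7 (2014).

\bibitem{AD} D. Ampelogiannis and B. Doyon, Rigorous bound on hydrodynamic diffusion for chaotic open spin chains, preprint (2025).

\bibitem{BBJ} M. Bauer, D. Bernard and T. Jin, Stochastic dissipative quantum spin chains (I): quantum fluctuating discrete hydrodynamics, \emph{SciPost Phys.} 3 (2017), 033.

\bibitem{CB} Z. Cai and T. Barthel, Algebraic versus exponential decoherence in dissipative many-particle systems, \emph{Phys. Rev. Lett.} 111 (2013), 150403.

\bibitem{CGG} F. Caravenna, G. Giacomin and M. Gubinelli, Large scale behavior of semiflexible heteropolymers, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 46 (2010); arXiv:0807.4232.

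\bibitem{CK} G.-Q. Chen and K. H. Karlsen, Quasilinear anisotropic degenerate parabolic equations with time-space dependent diffusion coefficients, \emph{Commun. Pure Appl. Anal.} 4 (2005).

\bibitem{CP} G.-Q. Chen and B. Perthame, Well-posedness for non-isotropic degenerate parabolic-hyperbolic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003).

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{LPS} G. T. Landi, D. Poletti and G. Schaller, Nonequilibrium boundary-driven quantum systems: models, methods, and properties, \emph{Rev. Mod. Phys.} 94 (2022), 045006.

\bibitem{LY} C. Landim and H.-T. Yau, Fluctuation-dissipation equation of asymmetric simple exclusion processes, \emph{Probab. Theory Related Fields} 108 (1997).

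\bibitem{Lin} G. Lindblad, Completely positive maps and entropy inequalities, \emph{Comm. Math. Phys.} 40 (1975).

\bibitem{MEP} M. V. Medvedyeva, F. H. L. Essler and T. Prosen, Exact Bethe ansatz spectrum of a tight-binding chain with dephasing noise, \emph{Phys. Rev. Lett.} 117 (2016), 137202.

\bibitem{NY} B. Nachtergaele and H.-T. Yau, Derivation of the Euler equations from quantum dynamics, \emph{Comm. Math. Phys.} 243 (2003).

\bibitem{OE} A. A. Ovchinnikov and N. S. Erikhman, Motion of a quantum particle in a stochastic medium, \emph{Sov. Phys. JETP} 40 (1975).

\bibitem{Qua} J. Quastel, Diffusion of color in the simple exclusion process, \emph{Comm. Pure Appl. Math.} 45 (1992).

\bibitem{Sch} J. Schenker, Diffusion in the mean for an ergodic Schr\"odinger equation perturbed by a fluctuating potential, \emph{Comm. Math. Phys.} 339 (2015); arXiv:1406.4932.

\bibitem{SVY} S. Sethuraman, S. R. S. Varadhan and H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, \emph{Comm. Pure Appl. Math.} 53 (2000).

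\bibitem{Spo} H. Spohn, Entropy production for quantum dynamical semigroups, \emph{J. Math. Phys.} 19 (1978).

\bibitem{Var} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, in \emph{Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, Longman, 1993.

\bibitem{Zn1} M. \v Znidari\v c, Exact solution for a diffusive nonequilibrium steady state of an open quantum chain, \emph{J. Stat. Mech.} (2010), L05002.

\bibitem{Zn2} M. \v Znidari\v c, Dephasing-induced diffusive transport in the anisotropic Heisenberg model, \emph{New J. Phys.} 12 (2010), 043001.

\bibitem{ZMCG} M. \v Znidari\v c, J. J. Mendoza-Arenas, S. R. Clark and J. Goold, Dephasing enhanced spin transport in the ergodic phase of a many-body localizable system, \emph{Ann. Phys. (Berlin)} 529 (2017), 1600298.

\end{thebibliography}

\end{document}
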